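\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\usepackage{geometry}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Lc}{\mathbb{L}}

\title{Donsker Classes Remain Donsker under Uniform Mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that if a stationary $\phi$-mixing sequence satisfies the central limit theorem for each square integrable function, then it satisfies it uniformly over every separable class that is Donsker for independent data. No entropy condition and no rate of mixing are assumed. In particular, Ibragimov's logarithmic condition $\sum_k \phi^{1/2}(2^k)<\infty$ suffices for the theorems of Ossiander and Pollard, and it carries the central limit theorem over from independent data in every separable Banach space. The main tool is a maximal inequality that compares the dependent empirical process with the independent one. Its proof gives each link of a chain its own block length and uses no coupling.
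\end{abstract}

\section{Introduction}

Uniform central limit theorems are well understood for independent data, and a long-standing problem is to determine how much of that theory survives dependence. Let $(X_i)_{i\in\mathbb Z}$ be strictly stationary with marginal law $P$, and write
\[
S_n[f]:=\sum_{i=1}^n (f(X_i)-Pf),\qquad G_n[f]:=n^{-1/2}S_n[f],\qquad \|G_n\|_\F:=\sup_{f\in\F}|G_n[f]|.
\]
Let $S_n^*$ and $G_n^*$ be the same processes for an IID sample $(X_i^*)_i$ from $P$. For uniformly mixing ($\phi$-mixing) sequences, this paper proves a comparison of the form
\begin{equation}\label{eq:intro}
\sup_n \E\|G_n\|_\F\le C\sup_n \E\|G_n^*\|_\F ,
\end{equation}
where $C$ does not depend on the class $\F$, and the corresponding statement for weak convergence.

For one function very little mixing is needed. Ibragimov \cite{Ibr} proved in 1975 that $G_n[f]$ is asymptotically normal for every $f\in L^2(P)$ when
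\begin{equation}\label{eq:ibr}
\sum_{k}\phi^{1/2}(2^k)<\infty ,
\end{equation}
which allows $\phi(k)$ to be as large as $(\log k)^{-3}$. The uniform theory asks for much more. Billingsley \cite{Bil} treated the empirical distribution function under $\sum_k k^2\phi^{1/2}(k)<\infty$. The theorems for general classes in \cite{AY,DMR,Rio98}, reviewed in \cite{DL} and \cite[Chapter 8]{Rio}, extend those of Ossiander \cite{Oss} and Pollard \cite{Pol}. They require an entropy condition and mixing coefficients that are at least summable. Shao and Yu \cite{SY} reached the rate \eqref{eq:ibr} for the empirical distribution function, but they use moments of fixed order, which pay only for polynomially many functions. In Banach spaces, the results of \cite{KP,Deh,Samur} rely on the geometry of the space or on tightness or approximation hypotheses. The recent maximal inequalities of Pouzo \cite{Pou} and of Deb and Mukherjee \cite{DM} allow non-summable coefficients. For $\beta$-mixing or $\tau$-mixing coefficients of order $k^{-a}$ with $a<1$, however, their bounds on $\E\|G_n\|_\F$ grow like a power of $n$.

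Two questions have therefore remained open, to the best of our knowledge. Do the classical uniform central limit theorems hold under \eqref{eq:ibr}? And is any condition on $\F$ needed beyond the Donsker property for independent data? For the law of large numbers, Nobel and Dembo \cite{ND} showed that the IID property alone suffices. This paper answers both questions: the theorems do hold under \eqref{eq:ibr}, and no further condition is needed, apart from the usual separability.

The standard method cannot give these answers. It couples blocks of length $m$ with independent blocks, at a cost of order $\sqrt n\,\phi(m)$ for a bounded class, and Bernstein's inequality for the coupled blocks costs a further $m/\sqrt n$. Both costs are small only if $m\phi(m)$ is small.

We start from the idea in \cite{Pou} that the block length should be chosen afresh for each link of a generic chain, with shorter blocks for links of larger entropy. (A scale-dependent block length also appears in \cite{DM}.) Here a link with entropy $2^l$ receives about $2^l$ blocks. The blocks are cut at stopping times and are not coupled, so no rate of mixing enters. Chaining accounts for only part of a general Donsker class, as is known from \cite{GZ,Tal87}. What is left is a class of non-negative functions with no useful entropy bound. For this part we show that a $\phi$-mixing sample splits into pieces that contain any prescribed set of values hardly more often than an independent sample does. We then apply the theorem of Park and Pham \cite{PP} on selector processes.

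Section \ref{sec:main} states the results and discusses their consequences. Section \ref{sec:proofs} contains the proofs, except for two lemmas and one computation, which are in the Appendix.

\section{A Maximal Inequality and a Uniform Central Limit Theorem}\label{sec:main}

We first sketch the argument, in order to motivate the definitions. Each $f\in\F$ is written as a chain $\sum_l\Delta_l f$, and each link is clipped at the height where its Gaussian and exponential deviations balance. The clipped links are summed with a Bernstein inequality that uses one mixing coefficient and the size of sums of single functions.

The part removed by clipping is bounded in absolute value. To do so, we give each observation a level, which counts the later observations that can already be foreseen when it is made. The observations of level $d$ behave like $O(d+1)$ independent samples whose size decreases geometrically in $d$. The assumption on $\F$, used at all these sample sizes, makes the sum over $d$ converge.

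Throughout, $\Lc$ is a universal constant whose value may change between occurrences, $\|\cdot\|_2$ is the norm of $L^2(P)$, and
\[
\eta:=2^{-10}.
\]

\paragraph{Measure of Dependence.} The $X_i$ take values in a measurable space $\X$. With $\mathcal M_a^b:=\sigma(X_i:a\le i\le b)$, let
\[
\phi(k):=\sup\{|\Pb(B\mid A)-\Pb(B)|: A\in\mathcal M_{-\infty}^0,\ \Pb(A)>0,\ B\in\mathcal M_k^\infty\}.
\]
The sequence is $\phi$-mixing if $\phi(k)\to0$. The convergence can be arbitrarily slow \cite{KO}. The only feature of $\phi$ that we use is the integer
\[
q:=\min\{k\ge1:\phi(k)\le\eta\}.
\]
We write $\rho(k)$ for the maximal correlation between $\mathcal M_{-\infty}^0$ and $\mathcal M_k^\infty$. It satisfies $\rho(k)\le2\phi^{1/2}(k)$; see \cite{Bra}.

\paragraph{Measure of Variability.} Let $\kappa_n$ be the least number such that
\[
\Pb\big(|G_m[g]|>\kappa_n\|g\|_2\big)\le\eta\qquad\text{for all } m\le n \text{ and } g\in L^2(P),
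\]
and let $\kappa_\infty:=\sup_n\kappa_n$. These quantities involve one function at a time. By Chebyshev's inequality,
\begin{equation}\label{eq:cheb}
\kappa_n\le32\sup\{(\E G_m[g]^2)^{1/2}:m\le n,\ \|g\|_2\le1\}.
\end{equation}

\paragraph{Measure of Complexity.} Call $\F\subseteq L^2(P)$ \emph{separable} if it has a countable subclass such that each $f\in\F$ is the limit, pointwise and in $L^2(P)$, of a sequence from that subclass. This condition serves only to avoid questions of measurability. We measure the size of $\F$ by its behavior on independent data, through any numbers $\Lambda,b\ge0$ such that
\begin{equation}\label{eq:iid}
\E\|S_m^*\|_\F\le\Lambda\sqrt m+b\qquad\text{for all }m\ge1.
\end{equation}
As in \cite{VW}, $\F$ is \emph{$P$-Donsker} if $\sup_{f\in\F}|f(x)-Pf|<\infty$ for every $x$ and $G_n^*$ converges weakly in $\ell^\infty(\F)$ to a tight limit.

\paragraph{Choice of block length.} The $l$-th link takes at most $2^{2^l}$ values as $f$ varies. For a confidence parameter $v\in\mathbb N$, its nominal block length is
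\begin{equation}\label{eq:block}
m_n(l):=\lfloor n/(v2^l)\rfloor.
\end{equation}
A block ends when the partial sum of the link has moved further than is typical in $m_n(l)$ steps. A large deviation forces $v2^l$ blocks to end early, and uniform mixing makes each early end unlikely, whatever happened before it. Unlike the choice in \cite{Pou}, \eqref{eq:block} does not involve the mixing coefficients.

\paragraph{Main Results.}

\begin{theorem}\label{thm:max}
Suppose that $q<\infty$ and that $\F$ is separable and satisfies \eqref{eq:iid}. Then, for every $n\in\mathbb N$,
\[
\E\max_{k\le n}\|S_k\|_\F\le\Lc\Big((\kappa_n+\sqrt q)\,\Lambda\sqrt n+q\,b\log^2(en)\Big).
\]
\end{theorem}

\begin{proof}
See Section \ref{sec:proof.max}.
\end{proof}

With $b=0$ this gives \eqref{eq:intro} with $C=\Lc(\kappa_\infty+\sqrt q)$. Conversely, \eqref{eq:intro} for classes with one element implies $\kappa_\infty\le C/\eta$. Thus a $\phi$-mixing sequence satisfies \eqref{eq:intro} for all separable classes as soon as it does so for single functions. The same is true of weak convergence.

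\begin{theorem}\label{thm:clt}
For a strictly stationary $\phi$-mixing sequence, the following are equivalent.
\begin{enumerate}
\item[(a)] For every $g\in L^2(P)$, $G_n[g]$ converges in law to a centered, possibly degenerate, normal variable.
\item[(b)] For every separable $P$-Donsker class $\F$, $G_n$ converges weakly in $\ell^\infty(\F)$ to a tight centered Gaussian process.
\end{enumerate}
Either statement implies $\kappa_\infty<\infty$.
\end{theorem}

\begin{proof}
See Section \ref{sec:proof.clt}.
\end{proof}

\subsection{Interpretation and Implications of Theorems \ref{thm:max} and \ref{thm:clt}}

\subsubsection{The $\sum_k\rho(2^k)<\infty$ case}

Ibragimov's theorem \cite{Ibr} states that if $\sum_k\rho(2^k)<\infty$ and $g\in L^2(P)$, then $\E G_n[g]^2$ has a finite limit $\sigma^2(g)$ and $G_n[g]$ converges in law to $N(0,\sigma^2(g))$. This supplies statement (a).

\begin{corollary}\label{cor:ibr}
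Suppose that the sequence is $\phi$-mixing and that $\sum_k\rho(2^k)<\infty$. Both conditions hold under \eqref{eq:ibr}.
\begin{enumerate}
\item For every separable $P$-Donsker class $\F$, $G_n$ converges weakly in $\ell^\infty(\F)$ to a tight centered Gaussian process with covariance $\lim_n\E G_n[f]G_n[g]$.
\item If $\X$ is a separable Banach space and $n^{-1/2}\sum_{i\le n}X_i^*$ converges in law, then $n^{-1/2}\sum_{i\le n}X_i$ converges in law to a Gaussian element of $\X$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part 1 follows from Theorem \ref{thm:clt} and Ibragimov's theorem. In part 2, every continuous linear functional is centered and square integrable under $P$. Let $\F$ be a countable norming subset of the dual unit ball. The map $x\mapsto(f(x))_{f\in\F}$ is an isometry of $\X$ onto a closed subspace of $\ell^\infty(\F)$. Hence $\F$ is $P$-Donsker, and the convergence in part 1 takes place in $\X$. The limit is Gaussian by (a).
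\end{proof}

Part 1 applies under Ossiander's condition $\int_0^1\sqrt{\log N_{[\,]}(\epsilon,\F,\|\cdot\|_2)}\,d\epsilon<\infty$, where $N_{[\,]}$ is the bracketing number. It also applies under Pollard's uniform entropy condition with a square integrable envelope. Neither the norm nor the moment assumption has to be strengthened. Donsker classes that satisfy neither condition are covered as well.

\subsubsection{Maximal inequality for arbitrarily slow mixing}

Under $\beta$-mixing or $\tau$-mixing, the bounds in \cite{Pou,DM} lose a power of $n$ when the coefficients decay like $k^{-a}$ with $a<1$. Under $\phi$-mixing no power of $n$ is lost, whatever the rate.

\begin{proposition}
If the sequence is $\phi$-mixing and $\F$ is separable and satisfies \eqref{eq:iid}, then $\E\|G_n\|_\F=O(n^\epsilon)$ for every $\epsilon>0$.
\end{proposition}

\begin{proof}
Let $V(n):=\sup\{(\E S_k[g]^2)^{1/2}:k\le n,\ \|g\|_2\le1\}$ and fix $r\in\mathbb N$. Setting aside the $r$ terms that follow the $n$-th gives the familiar recursion $V(2n)\le(2+2\rho(r))^{1/2}V(n)+r$. Since $\rho(r)\to0$, it follows that $V(n)=O(n^{1/2+\epsilon})$. Now use \eqref{eq:cheb} and Theorem \ref{thm:max}.
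\end{proof}

\subsubsection{Exponential tails}

\begin{proposition}
In Theorem \ref{thm:max}, suppose also that $b=0$ and that $|f|\le1$ for all $f\in\F$. Then, for all $n,u\in\mathbb N$,
\[
\Pb\Big(\max_{k\le n}\|S_k\|_\F>\Lc\big((\kappa_n+\sqrt q)\Lambda\sqrt{nu}+qu\big)\Big)\le64^{-u}.
\]
Consequently, if $\kappa_\infty<\infty$, then $\limsup_n\|S_n\|_\F/\sqrt{n\log\log n}\le\Lc(\kappa_\infty+\sqrt q)\Lambda$ almost surely.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:max} and Markov's inequality, Lemma \ref{lem:bern} below applies with $w=2$ and $A=\Lc(\kappa_n+\sqrt q)\Lambda$. For the last claim, take $n=2^j$ and $u=\lceil\log j\rceil$, and use the Borel--Cantelli lemma.
\end{proof}

For comparison, the constants in Samson's inequalities \cite{Sam} stay bounded under $\sum_k\phi^{1/2}(k)<\infty$. Those inequalities give concentration around the mean, which we do not claim.

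\subsubsection{The role of uniform mixing}

Ibragimov's theorem needs only the condition on $\rho$. Corollary \ref{cor:ibr} is false under that condition alone, even for a countable class of sets.

\begin{example}\label{exa}
Let $\X=\prod_{n\ge1}\{-1,1\}^{N_n}$, and write $x^{(n)}$ for the $n$-th component of $x$. Let the scalar coordinates of $(X_i)_i$ be independent stationary symmetric Markov chains on $\{-1,1\}$ with one-step correlation $1/2$. The maximal correlation of independent families is the largest of the individual ones \cite{Bra}, so $\rho(k)=2^{-k}$.

Call $y,z\in\{-1,1\}^{N_n}$ close if $\langle y,z\rangle\ge2^{-n}N_n$. Let $\F_n$ consist of the functions $1\{x^{(n)}\in A\}$, where $A$ is a set of at most $n$ pairwise close points, and let $\F=\bigcup_n\F_n$. If $N_n$ grows fast enough, then $\F$ is $P$-Donsker, and yet $\Pb(\|G_n\|_\F\ge\sqrt n/2)\ge1/2$ for all $n$. Appendix \ref{app:example} verifies both claims. $\triangle$
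\end{example}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:max}}\label{sec:proof.max}

The proof rests on two lemmas. The first controls the clipped links.

\begin{lemma}\label{lem:bern}
Let $q<\infty$ and let $\Hc$ be a separable class with $|h-Ph|\le w$ for all $h\in\Hc$. Suppose that $\Pb(\|S_m\|_\Hc>A\sqrt m)\le\eta$ for all $m\le n$. Then, for every $u\in\mathbb N$,
\[
\Pb\Big(\max_{k\le n}\|S_k\|_\Hc>4A\sqrt{nu}+8qwu\Big)\le64^{-u}.
\]
\end{lemma}

\begin{proof}
See Appendix \ref{app:bern}.
\end{proof}

The second controls non-negative functions. For a finite class $\Hc$ of such functions and $\mu>0$, let
\[
M(\mu,\Hc):=\E\max_{h\in\Hc}\sum_{i\le\Pi_\mu}h(X_i^*),
\]
where $\Pi_\mu$ is Poisson with mean $\mu$ and independent of $(X_i^*)_i$.

\begin{lemma}\label{lem:levels}
Let $\X$ be finite, with $P(x)>0$ for all $x$. Let $Y_1,\dots,Y_N$ each have law $P$, and suppose that
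\begin{equation}\label{eq:onestep}
\Pb(B\mid Y_1,\dots,Y_t)\le\Pb(B)+\eta\qquad\text{for all $t$ and all }B\in\sigma(Y_{t+1},\dots,Y_N).
\end{equation}
Put $\mu_d:=2^{22}N4^{-d}$. There are random integers $\ell_1,\dots,\ell_N\ge0$ and an event $\Ev$ with $\Pb(\Ev)\ge31/32$ such that the following hold for every integer $d\ge0$.
\begin{enumerate}
\item[(i)] For every finite class $\Hc$ of non-negative functions,
\[
\Pb\Big(\Ev,\ \max_{h\in\Hc}\sum_{j:\,\ell_j=d}h(Y_j)>\Lc(d+1)M(\mu_d,\Hc)\Big)\le\frac{2^{-d}}{64}.
\]
\item[(ii)] For every $U\subseteq\X$ and $k\in\mathbb N$,
\[
\Pb\big(\Ev,\ \#\{j:\ell_j\ge d,\ Y_j\in U\}\ge k\big)\le32^{-k}e^{2\mu_dP(U)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
See Section \ref{sec:proof.levels}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
\textbf{Step 1: Reductions.} If $n<q$, the left side is at most $n(\Lambda+b)\le\Lambda\sqrt{qn}+qb$. So let $n\ge q$, and put $N:=\lceil n/q\rceil\le2n/q$. By separability and monotone convergence we may take $\F$ finite. We may also assume that $0\in\F$ and that $Pf=0$ for all $f\in\F$.

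Replace each $f$ by its conditional expectation given a finite partition of $\X$. This preserves \eqref{eq:iid}, by Jensen's inequality, and a suitable partition changes the functions arbitrarily little in $L^1(P)$. Recording only the cell that contains $X_i$ increases neither $\phi$ nor $\kappa_n$. We may therefore assume that $\X$ is finite and that $P(x)>0$ for all $x$. We keep the original values of $q$ and $\kappa_n$.

\medskip\noindent
\textbf{Step 2: The chain.} Let $(W_f)_{f\in\F}$ be centered Gaussian with covariance $P(fg)$. The multivariate central limit theorem, Fatou's lemma and \eqref{eq:iid} give $\E\max_fW_f\le\Lambda$. The majorizing measure theorem \cite[Theorem 2.4.1]{Tal14} provides increasing partitions $\mathcal T_l$ of $\F$, with $\#\mathcal T_0=1$ and $\#\mathcal T_l\le2^{2^l}$, such that
\[
\max_{f\in\F}\sum_{l\ge0}2^{l/2}\operatorname{diam}T_l(f)\le\Lc\,\E\max_fW_f .
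\]
Here $T_l(f)$ is the cell containing $f$, and diameters are taken in $L^2(P)$. We may assume that the cells are singletons for large $l$. Choose a representative of each cell, with $0$ representing $\F$. Let $\pi_lf$ be the representative of $T_l(f)$, and let $\Delta_lf:=\pi_lf-\pi_{l-1}f$. Then $f=\sum_{l\ge1}\Delta_lf$, the link $\Delta_lf$ takes at most $2^{2^l}$ values as $f$ varies, and
\[
\Gamma:=\max_{f\in\F}\sum_{l\ge1}2^{l/2}\|\Delta_lf\|_2\le\Lc\Lambda .
\]

Write $[y]_a:=\max\{-a,\min\{y,a\}\}$. For $\mu>0$ define
\[
a_l(f):=2^{-l/2}\|\Delta_lf\|_2,\qquad f^\mu:=\sum_{l\ge1}[\Delta_lf]_{\sqrt\mu\,a_l(f)},\qquad \Hc_\mu:=\{|f-f^\mu|:f\in\F\}.
\]
Since $|y-[y]_a|\le y^2/a$ for $a>0$,
\begin{equation}\label{eq:L1}
P|f-f^\mu|\le\Gamma/\sqrt\mu .
\end{equation}

\medskip\noindent
\textbf{Step 3: The clipped links.} Fix $v\in\mathbb N$. Apply Lemma \ref{lem:bern} to the single function $g=[\Delta_lf]_{\sqrt\mu a_l(f)}$, with $A=\kappa_n\|\Delta_lf\|_2$, $w=2\sqrt\mu\,a_l(f)$ and $u=v2^l$. This choice of $u$ corresponds to the block length \eqref{eq:block}. Outside an event of probability $64^{-v2^l}$,
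\[
\max_{k\le n}|S_k[g]|\le v\,(4\kappa_n\sqrt n+16q\sqrt\mu)\,2^{l/2}\|\Delta_lf\|_2 .
\]
The bound holds for all links at once outside an event of probability $\sum_{l\ge1}2^{2^l}64^{-v2^l}\le2^{-v}$. Summing over $l$ and integrating the tail gives
\begin{equation}\label{eq:clipped}
\E\max_{k\le n}\max_{f\in\F}|S_k[f^\mu]|\le\Lc(\kappa_n\sqrt n+q\sqrt\mu)\Gamma .
\end{equation}

\medskip\noindent
\textbf{Step 4: The remainder on independent data.} This step is the argument of Gin\'e and Zinn \cite{GZ}. Let $(\varepsilon_i)_i$ be independent symmetric signs. Symmetrization, the contraction principle \cite[Theorem 4.12]{LT} and \eqref{eq:L1} give, for $m\ge1$,
\[
\E\max_{h\in\Hc_\mu}\sum_{i\le m}h(X_i^*)\le\frac{m\Gamma}{\sqrt\mu}+4\,\E\max_f\Big|\sum_{i\le m}\varepsilon_if(X_i^*)\Big|+4\,\E\max_f\Big|\sum_{i\le m}\varepsilon_if^\mu(X_i^*)\Big|.
\]
The first expectation on the right is at most $2(\Lambda\sqrt m+b)$, because the functions are centered. The second is at most $\Lc(\sqrt m+\sqrt\mu)\Gamma$. This follows from Step 3 applied to the IID sequence $(\varepsilon_i,X_i^*)_i$, for which $q=1$ and $\kappa_\infty\le32$. Averaging over $m=\Pi_\mu$, we obtain
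\begin{equation}\label{eq:M}
M(\mu,\Hc_\mu)\le\Lc\big(\Lambda\sqrt\mu+b\min\{1,\mu\}\big)\qquad\text{for all }\mu>0 .
\end{equation}

\medskip\noindent
\textbf{Step 5: The remainder on dependent data.} The variables $Y_j:=X_{jq}$, $j\le N$, satisfy \eqref{eq:onestep}. Take $\mu_d$, $\ell_j$ and $\Ev$ from Lemma \ref{lem:levels}, and let
\[
Z:=\max_{h\in\Hc_{\mu_0}}\sum_{j\le N}h(Y_j).
\]
For $d,l\ge1$ let $U_{d,l}(f):=\{|\Delta_lf|>\sqrt{\mu_d}\,a_l(f)\}$, so that $P(U_{d,l}(f))\le2^l/\mu_d$. Since $\sqrt{\mu_{d-1}}=2\sqrt{\mu_d}$,
\[
|f^{\mu_{d-1}}-f^{\mu_d}|\le\sum_{l\ge1}\sqrt{\mu_d}\,a_l(f)\,1_{U_{d,l}(f)} .
\]
At the point $Y_j$, bound $|f-f^{\mu_0}|$ by $|f-f^{\mu_{\ell_j}}|+\sum_{d=1}^{\ell_j}|f^{\mu_{d-1}}-f^{\mu_d}|$. This gives
\begin{equation}\label{eq:Z}
Z\le\sum_{d\ge0}\max_{h\in\Hc_{\mu_d}}\sum_{j:\,\ell_j=d}h(Y_j)+\max_{f\in\F}\sum_{d,l\ge1}\sqrt{\mu_d}\,a_l(f)\,\#\{j:\ell_j\ge d,\ Y_j\in U_{d,l}(f)\}.
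\end{equation}

By Lemma \ref{lem:levels}(i) and \eqref{eq:M}, on $\Ev$ and outside an event of probability $1/32$, the first term in \eqref{eq:Z} is at most
\[
\Lc\sum_{d\ge0}(d+1)\big(\Lambda\sqrt{\mu_d}+b\min\{1,\mu_d\}\big)\le\Lc\big(\Lambda\sqrt N+b\log^2(eN)\big).
\]
For the second term, use Lemma \ref{lem:levels}(ii) with $k=2d\,2^l$. On $\Ev$, all the counts in \eqref{eq:Z} are at most $2d\,2^l$, outside an event of probability
\[
\sum_{d,l\ge1}2^{2^l}e^{2\cdot2^l}32^{-2d2^l}\le\sum_{d,l\ge1}2^{-6d2^l}\le\frac1{16}.
\]
In that case the second term is at most $2\Gamma\sqrt{\mu_0}\sum_{d}d\,2^{-d}\le\Lc\Lambda\sqrt N$. Altogether,
\begin{equation}\label{eq:Zprob}
\Pb(Z>z_0)\le\tfrac18\qquad\text{for some }z_0\le\Lc\big(\Lambda\sqrt N+b\log^2(eN)\big).
\end{equation}

\medskip\noindent
\textbf{Step 6: From probability to expectation.} We use Hoffmann-J{\o}rgensen's argument, adapted to $\phi$-mixing as in \cite{Pel}. Let $H:=\max_{h\in\Hc_{\mu_0}}h$ and $Z':=\max_{j\le N}H(Y_j)$. Given $z\ge z_0$, let $\tau$ be the first $t$ with $\max_h\sum_{j\le t}h(Y_j)>z$. If $Z>3z$ and $Z'\le z$, then $\tau\le N$ and $\max_h\sum_{j>\tau}h(Y_j)>z$. For fixed $t$ we have $\max_h\sum_{j>t}h(Y_j)\le Z$. So \eqref{eq:onestep} and \eqref{eq:Zprob} give
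\[
\Pb(Z>3z)\le\Pb(Z'>z)+(\tfrac18+\eta)\,\Pb(Z>z).
\]
Integrating, $\frac13\E Z\le z_0+\E Z'+\frac16\E Z$. Since $\mu_0\ge N$,
\[
\Pb(Z'>z)\le\min\{1,NP(H>z)\}\le2\big(1-e^{-\mu_0P(H>z)}\big)=2\,\Pb\Big(\max_{i\le\Pi_{\mu_0}}H(X_i^*)>z\Big)
\]
for all $z>0$, and so $\E Z'\le2M(\mu_0,\Hc_{\mu_0})$. With \eqref{eq:M}, this yields $\E Z\le\Lc(\Lambda\sqrt N+b\log^2(eN))$.

Finally, split $\{1,\dots,Nq\}$ into residue classes modulo $q$. By stationarity and \eqref{eq:L1},
\[
\E\max_{k\le n}\max_{f\in\F}|S_k[f-f^{\mu_0}]|\le q\,\E Z+\frac{n\Gamma}{\sqrt{\mu_0}}\le\Lc\big(\Lambda\sqrt{qn}+qb\log^2(en)\big).
\]
Adding \eqref{eq:clipped} with $\mu=\mu_0$, for which $q\sqrt{\mu_0}\le\Lc\sqrt{qn}$, completes the proof.
\end{proof}

\subsubsection{Proof of Lemma \ref{lem:levels}}\label{sec:proof.levels}

Let $\G_t:=\sigma(Y_1,\dots,Y_t)$, with $\G_0$ trivial. Statements that condition on a stopping time are meant on the event that it is finite.

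\medskip\noindent
\textbf{Step 1: The past foresees little.} For $B\subseteq\{1,\dots,N\}\times\X$ let $|B|:=\sum_{(j,x)\in B}P(x)$, and call $j$ a visit to $B$ if $(j,Y_j)\in B$. Let $\tau$ be a stopping time and $B$ a $\G_\tau$-measurable set with $|B|\le2\eta$. On an atom of $\G_\tau$ both $\tau$ and $B$ are constant. So, by \eqref{eq:onestep}, a visit after $\tau$ has conditional probability at most $|B|+\eta\le3\eta$. Repeating this at the successive visits, the number $V$ of visits after $\tau$ satisfies
\begin{equation}\label{eq:visits}
\Pb(V\ge k\mid\G_\tau)\le(3\eta)^k,\qquad\E[V\mid\G_\tau]\le4\eta .
\end{equation}

Define the $\G_t$-measurable set
\[
B_t:=\{(j,x):j>t,\ \Pb(Y_j=x\mid\G_t)>P(x)/\eta\}.
\]
Then $B_0$ is empty, and we claim that $|B_t|\le\eta$ for all $t$. Every $(j,x)\in B_t$ has $P(x)<\eta$. If $|B_t|>\eta$ on some atom of $\G_t$, there is therefore a set $B\subseteq B_t$ with $\eta<|B|\le2\eta$. The conditional mean number of visits to $B$ exceeds $|B|/\eta>1$, which contradicts \eqref{eq:visits}.

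\medskip\noindent
\textbf{Step 2: Levels.} For $1\le j\le N$ let
\[
s(j):=\max\{t:0\le t<j,\ (j,Y_j)\notin B_t\}.
\]
This variable is $\G_j$-measurable. Say that $j$ is \emph{pending at} $t$ if $s(j)<t<j$, and let $D_t$ be the number of indices pending at $t$. An index pending at $t$ is a visit to $B_t$. Hence, for every stopping time $\tau$,
\begin{equation}\label{eq:pending}
\Pb(D_\tau\ge k\mid\G_\tau)\le(3\eta)^k,\qquad\E[D_\tau\mid\G_\tau]\le4\eta .
\end{equation}
A later index that is not pending has a bounded conditional density: for every fixed $j$ and $U\subseteq\X$,
\begin{equation}\label{eq:fresh}
\Pb\big(Y_j\in U,\ s(j)\ge\tau\mid\G_\tau\big)\le P(U)/\eta .
\end{equation}
To see this, fix $x\in U$ and let $\sigma$ be the first $t$ with $\tau\le t<j$ and $(j,x)\notin B_t$, or $\infty$ if there is none. Then $\sigma$ is a stopping time and $\{Y_j=x,\ s(j)\ge\tau\}=\{Y_j=x,\ \sigma<\infty\}$. On $\{\sigma=t\}$ we have $\Pb(Y_j=x\mid\G_t)\le P(x)/\eta$. Summing over $t$ and $x$ proves \eqref{eq:fresh}.

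Now define
\[
\ell_j:=\lfloor D_j/2\rfloor,\qquad\omega_d:=32N8^{-d},\qquad\Ev:=\big\{\#\{1\le t\le N:D_t\ge d\}\le\omega_d\text{ for all }d\ge0\big\}.
\]
We call $\ell_j$ the level of $j$. The condition for $d=0$ always holds. By \eqref{eq:pending} and Markov's inequality, $\Pb(\Ev^c)\le\sum_{d\ge1}N(3\eta)^d/\omega_d\le1/32$.

\medskip\noindent
\textbf{Step 3: Three types of pairs.} Fix $d\ge0$. If $d\ge1$, let $T(i)$ be the $d$-th smallest index pending at $i$, or $\infty$ if $D_i<d$. If $d=0$, let $T(i):=i$. Whether $j$ is pending at $i$ is known at time $j$. So $T(i)$ is a stopping time, and by \eqref{eq:pending},
\begin{equation}\label{eq:T}
\Pb(T(i)<\infty\mid\G_i)\le(3\eta)^d .
\end{equation}
If $\ell_i\ge d$, then $T(i)<\infty$, and at least $d$ of the indices pending at $i$ come after $T(i)$. These remain pending up to time $T(i)$, so
\begin{equation}\label{eq:stay}
\ell_i\ge d\quad\Longrightarrow\quad D_t\ge d\ \text{ for all }i\le t\le T(i).
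\end{equation}
Call a pair $i<j$
\begin{itemize}
\item \emph{tied} if $j$ is pending at $i$ or at $T(i)$;
\item \emph{near} if $s(j)\ge i$ and $j\le T(i)$;
\item \emph{far} if $s(j)\ge T(i)$.
\end{itemize}
Every pair is of exactly one type, and the type is $\G_j$-measurable. By \eqref{eq:pending}, \eqref{eq:fresh} and \eqref{eq:T},
\begin{equation}\label{eq:steps}
\begin{aligned}
\sum_{j>i}\Pb\big((i,j)\text{ is tied}\mid\G_i\big)&\le8\eta,\\
\Pb\big((i,j)\text{ is near},\ Y_j\in U\mid\G_i\big)&\le P(U)/\eta,\\
\Pb\big((i,j)\text{ is far},\ Y_j\in U\mid\G_i\big)&\le(3\eta)^dP(U)/\eta .
\end{aligned}
\end{equation}

\medskip\noindent
\textbf{Step 4: Counting tuples.} Fix $k\ge1$ and sets $U_1,\dots,U_k\subseteq\X$. Assign a type to each position $p\in\{2,\dots,k\}$, and regard position $1$ as far. Let $r_1$ and $r_2$ be the numbers of far and near positions, and let $r:=r_1+r_2$. Let $C$ be the number of tuples $j_1<\dots<j_k$ such that $\ell_{j_p}\ge d$ and $Y_{j_p}\in U_p$ for all $p$, and $(j_{p-1},j_p)$ has the assigned type for all $p\ge2$. We claim that
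\begin{equation}\label{eq:count}
\E[C\,1_\Ev]\le(8\eta)^{k-r}\,\frac{(2\omega_d/\eta)^r}{r!}\prod_{p\text{ not tied}}P(U_p).
\end{equation}

Put $j_0:=0$ and consider the gaps $j_p-j_{p-1}$. Those at far positions add up to at most $N$. At a near position, \eqref{eq:stay} gives $D_t\ge d$ for all $t\in(j_{p-1},j_p]$. On $\Ev$, the gaps at near positions therefore add up to at most $\omega_d$. Thus the vector of gaps at the positions that are not tied lies in a non-random set with at most
\[
\frac{N^{r_1}}{r_1!}\cdot\frac{\omega_d^{r_2}}{r_2!}
\]
elements.

Fix such a vector. Drop the event $\Ev$ and the conditions on the levels, and keep only their consequence $T(j_k)<\infty$. Conditioning on $\G_{j_k}$ turns this last requirement into a factor $(3\eta)^d$, by \eqref{eq:T}. Then remove the positions $p=k,k-1,\dots,2$ in turn, conditioning on $\G_{j_{p-1}}$ and using \eqref{eq:steps}. This is legitimate because the remaining requirements at positions before $p$ are $\G_{j_{p-1}}$-measurable. At a tied position we sum over $j_p$. At any other position, $j_p$ is determined by $j_{p-1}$ and the fixed gap. Position $1$ contributes $P(U_1)$. The factor $(3\eta)^d$ occurs once at the end and once for each far position other than the first. So the expected number of tuples with the given gaps is at most
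\[
(8\eta)^{k-r}(3\eta)^{dr_1}\eta^{-r}\prod_{p\text{ not tied}}P(U_p).
\]
Since $N(3\eta)^d\le\omega_d$ and $1/(r_1!\,r_2!)\le2^r/r!$, \eqref{eq:count} follows.

\medskip\noindent
\textbf{Step 5: Proof of (ii).} Take $U_p=U$ for all $p$. The right side of \eqref{eq:count} is then at most $(8\eta)^k\exp(\omega_dP(U)/(4\eta^2))$. There are $3^{k-1}$ assignments of types. Moreover, $24\eta\le1/32$ and $\omega_d/(4\eta^2)\le2\mu_d$. If $k$ indices of level at least $d$ have their values in $U$, then $C\ge1$ for some assignment. Markov's inequality gives (ii).

\medskip\noindent
\textbf{Step 6: Proof of (i).} At any time $t$, at most $2d+2$ indices of level $d$ are pending. Indeed, if $j$ is the smallest of them, then all the others are pending at $j$, and $D_j\le2d+1$. Consider the graph whose vertices are the indices of level $d$ and whose edges are the tied pairs. Each vertex has at most $4d+4$ later neighbors. Every subgraph therefore has a vertex of degree at most $8d+8$, and the graph can be properly colored with $9(d+1)$ colors.

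On $\Ev$, let $\mathcal J$ be the family of independent sets of this graph. Off $\Ev$, let $\mathcal J:=\{\emptyset\}$. The coloring shows that, on $\Ev$,
\[
\max_{h\in\Hc}\sum_{j:\,\ell_j=d}h(Y_j)\le9(d+1)\max_{J\in\mathcal J}\max_{h\in\Hc}\sum_{j\in J}h(Y_j).
\]
Take $U_p=\{x_p\}$ and sum \eqref{eq:count} over the $2^{k-1}$ assignments with no tied position. With $\nu:=4\omega_d/\eta$, we get, for all $k\ge1$ and $x_1,\dots,x_k\in\X$,
\begin{equation}\label{eq:spread}
\E\,\#\big\{j_1<\dots<j_k:\{j_1,\dots,j_k\}\in\mathcal J,\ Y_{j_p}=x_p\text{ for all }p\big\}\le\frac{\nu^k}{k!}\prod_{p=1}^kP(x_p).
\end{equation}
Since $\nu/\mu_d=2^{-d}/32$, part (i) follows from Lemma \ref{lem:PP} in Appendix \ref{app:PP} with $\mu=\mu_d$. \qed

\subsection{Proof of Theorem \ref{thm:clt}}\label{sec:proof.clt}

A class with one square integrable element is $P$-Donsker, so (b) implies (a). Assume (a).

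We first show that $\kappa_\infty<\infty$. For $a\in\mathbb N$ let
\[
K_a:=\Big\{g\in L^2(P):\sup_m\Pb(|G_m[g]|>a)\le\eta/2\Big\}.
\]
These sets are closed, by the portmanteau theorem, and they cover $L^2(P)$, by (a). By Baire's theorem, some $K_a$ contains a closed ball with center $g_0$ and radius $r>0$. If $\|g\|_2\le r$, writing $g=(g_0+g)-g_0$ gives $\Pb(|G_m[g]|>2a)\le\eta$ for all $m$. Hence $\kappa_\infty\le2a/r$.

Let $\F$ be a separable $P$-Donsker class, and let $\F_\delta:=\{f-g:f,g\in\F,\ \operatorname{Var}_P(f-g)<\delta^2\}$, which is also separable. We use three standard consequences of the Donsker property \cite[Section 2.3]{VW}. The class $\F$ is totally bounded for the semimetric $\operatorname{Var}_P^{1/2}(f-g)$, it satisfies $\E\|S_1^*\|_\F<\infty$, and
\[
\lim_{\delta\downarrow0}\limsup_{m\to\infty}\E\|G_m^*\|_{\F_\delta}=0 .
\]
Given $\epsilon>0$, choose $\delta$ and $m_0$ such that $\E\|G_m^*\|_{\F_\delta}\le\epsilon$ for all $m\ge m_0$. Then $\F_\delta$ satisfies \eqref{eq:iid} with $\Lambda=\epsilon$ and $b=2m_0\E\|S_1^*\|_\F$. Theorem \ref{thm:max} gives
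\[
\limsup_{n\to\infty}\E\|G_n\|_{\F_\delta}\le\Lc(\kappa_\infty+\sqrt q)\,\epsilon .
\]
So $G_n$ is asymptotically equicontinuous on a totally bounded set. By (a) and the Cram\'er--Wold device, its finite-dimensional laws converge to centered Gaussian laws. Statement (b) follows from \cite[Theorems 1.5.4 and 1.5.7]{VW}. \qed

\appendix
\pagebreak
\begin{center}
{\huge Appendix}
\end{center}

\section{Proof of Lemma \ref{lem:bern}}\label{app:bern}

The estimate for one block is an Ottaviani argument of the kind used in \cite{Pel}. Counting crossings that occur too quickly is a device familiar from exit time estimates for diffusions \cite{BB}.

If $u>n$ there is nothing to prove, because $\|S_k\|_\Hc\le nw$. Otherwise let $m:=\lfloor n/u\rfloor$, $a:=A\sqrt m$ and $R_k:=S_{\min\{k,n\}}$, and write $\|\cdot\|$ for $\|\cdot\|_\Hc$. By stationarity and the definition of $q$,
\begin{equation}\label{eq:cond}
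\Pb\big(\|R_{t'}-R_{t+q}\|>a\mid\mathcal M_{-\infty}^t\big)\le2\eta\qquad\text{whenever }t\ge0\text{ and }t+q\le t'\le t+q+m .
\end{equation}
Define stopping times by $\sigma_0:=0$ and
\[
\tau_r:=\inf\{t>\sigma_{r-1}:\|R_t-R_{\sigma_{r-1}}\|>2a+2qw\},\qquad\sigma_r:=\tau_r+q .
\]
The $r$-th block runs from $\sigma_{r-1}$ to $\sigma_r$. Call it \emph{short} if $\tau_r\le\sigma_{r-1}+m<\infty$. This event is determined at time $\sigma_r$.

Work on $\{\sigma_{r-1}=s\}$, and put $t':=s+q+m$. If the block is short, then $\|R_{\tau_r+q}-R_{s+q}\|>2a$. Hence
\[
\|R_{t'}-R_{s+q}\|>a\qquad\text{or}\qquad\|R_{t'}-R_{\tau_r+q}\|>a .
\]
For the first event use \eqref{eq:cond} with $t=s$. For the second use it on each of the events $\{\tau_r=t\}$, $s<t\le s+m$. It follows that the block is short with probability at most $4\eta$, given $\mathcal M_{-\infty}^s$. Any $u$ prescribed blocks are therefore all short with probability at most $(4\eta)^u$.

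Within a block, $R$ stays within $2a+2qw+(q+1)w\le2a+4qw$ of its starting value. If $\tau_{2u}=\infty$, then
\[
\max_{k\le n}\|S_k\|\le2u(2a+4qw)\le4A\sqrt{nu}+8qwu .
\]
If $\tau_{2u}<\infty$, then $\tau_{2u}\le n$, because $R$ is constant after time $n$. A block that is not short has $\tau_r-\sigma_{r-1}>n/u$, so at least $u$ of the first $2u$ blocks are short. This has probability at most $\binom{2u}{u}(4\eta)^u\le(16\eta)^u=64^{-u}$. \qed

\section{A Consequence of the Park--Pham Theorem}\label{app:PP}

Park and Pham \cite{PP} proved the following conjecture of Talagrand. There is a universal constant $L_0$ with this property. Let $V$ be a finite set and $0<p<1$, and let $V_p$ contain each element of $V$ independently with probability $p$. For a finite family of functions $\lambda:V\to[0,\infty)$, put $\Psi(I):=\max_\lambda\sum_{v\in I}\lambda(v)$. Then there is a family $\mathcal C$ of subsets of $V$ with
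\begin{equation}\label{eq:small}
\sum_{I\in\mathcal C}p^{\#I}\le\tfrac12
\end{equation}
such that every $I'\subseteq V$ with $\Psi(I')>L_0\,\E\Psi(V_p)$ contains a member of $\mathcal C$.

\begin{lemma}\label{lem:PP}
Let $\X$ be finite with $P(x)>0$ for all $x$, and let $Y_1,\dots,Y_N$ be random elements of $\X$. Let $\mathcal J$ be a random non-empty family of subsets of $\{1,\dots,N\}$ that is closed under taking subsets and satisfies \eqref{eq:spread} for some $\nu>0$. Then, for every $\mu\ge\nu$ and every finite class $\Hc$ of non-negative functions,
\[
\Pb\Big(\max_{J\in\mathcal J}\max_{h\in\Hc}\sum_{j\in J}h(Y_j)>2L_0M(\mu,\Hc)\Big)\le\frac{\nu}{2\mu}.
\]
\end{lemma}

\begin{proof}
We may assume that $M(\mu,\Hc)>0$, since otherwise every $h$ vanishes. For a large integer $Q$, let
\[
Q_x:=\lceil QP(x)\rceil,\qquad V:=\{(x,i):x\in\X,\ 1\le i\le Q_x\},\qquad p:=\mu/Q .
\]
Apply the theorem to the functions $(x,i)\mapsto h(x)$, $h\in\Hc$. The numbers of elements of $V_p$ above the different points $x$ are independent binomial variables. As $Q\to\infty$ they converge in law, with bounded second moments, to Poisson variables with means $\mu P(x)$. Hence $\E\Psi(V_p)\le2M(\mu,\Hc)$ for large $Q$.

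Given $(Y_j)_j$ and $\mathcal J$, attach to the $Y_j$ independent labels, uniform on $\{1,\dots,Q_{Y_j}\}$. This produces points $\widetilde Y_1,\dots,\widetilde Y_N$ of $V$, which are distinct with probability $1-o(1)$ as $Q\to\infty$. Suppose that they are distinct and that the event in the lemma occurs. Since $\mathcal J$ is closed under taking subsets, some $I\in\mathcal C$ then equals $\{\widetilde Y_j:j\in J\}$ for a set $J\in\mathcal J$ with $\#J=\#I$.

By \eqref{eq:small}, each $I\in\mathcal C$ has $k:=\#I\ge1$. Sum \eqref{eq:spread} over the $k!$ orderings of $I$, and multiply by the probability of the required labels. The probability that $I$ arises as above is at most
\[
\nu^k\prod_{(x,i)\in I}\frac{P(x)}{Q_x}\le\Big(\frac\nu Q\Big)^k\le\frac\nu\mu\,p^k .
\]
Sum over $I\in\mathcal C$ using \eqref{eq:small}, and let $Q\to\infty$.
\end{proof}

\section{Details for Example \ref{exa}}\label{app:example}

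Fix $n$ and write $N=N_n$. By Hoeffding's inequality, a uniform point of $\{-1,1\}^N$ is close to a given point with probability at most $p:=\exp(-4^{-n}N/2)$. In particular, $Pf\le p$ for all $f\in\F_n$.

If $c$ of $m$ independent observations fall in one of the sets $A$, they form $c(c-1)$ ordered close pairs. The expected number of such pairs in the sample is at most $m^2p$. For $m\le p^{-1/2}$ this gives
\[
\E(\|S_m^*\|_{\F_n}-1)_+\le m\sqrt p+mp\le2p^{1/4}\sqrt m .
\]
For $m>p^{-1/2}$, apply the classical Bernstein inequality to each of the $2^N$ singletons. Since $A$ has at most $n$ points,
\[
\E\|S_m^*\|_{\F_n}\le\Lc n\big(\sqrt{mN2^{-N}}+N\big)\le\Lc n\big(\sqrt{N2^{-N}}+Np^{1/4}\big)\sqrt m .
\]
Both coefficients of $\sqrt m$ tend to zero as $N\to\infty$. For $N_n$ large enough, therefore, $\E(\|S_m^*\|_{\F_n}-1)_+\le2^{-n}\sqrt m$ for all $m$. It follows that $\E\sup_{n>n_0}\|G_m^*\|_{\F_n}\le m^{-1/2}+2^{-n_0}$. Since $\bigcup_{n\le n_0}\F_n$ is finite for every $n_0$, $\F$ is $P$-Donsker, by \cite[Theorems 1.5.4 and 1.5.6]{VW}.

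For the dependent sequence and $i,j\le n$, the quantity $\langle X_i^{(n)},X_j^{(n)}\rangle/N$ is an average of $N$ independent signs with mean $2^{-|i-j|}\ge2\cdot2^{-n}$. For $N_n$ large enough, $p\le1/2$ and the points $X_1^{(n)},\dots,X_n^{(n)}$ are pairwise close with probability at least $1/2$. On that event they form one of the sets $A$, and so $\|G_n\|_\F\ge\sqrt n(1-p)\ge\sqrt n/2$.

\end{document}
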